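\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\Xs}{\mathcal{X}}
\newcommand{\Qs}{\mathcal{Q}}
\newcommand{\Ds}{\mathcal{D}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pad}{\mathsf{pad}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Sim}{\mathsf{Sim}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\begin{document}

\title{Making Superposition Queries Classical}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

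\begin{abstract}
A superposition attack queries a classical algorithm, such as a signer, on a quantum superposition of inputs. We show that such attacks can be prevented generically and unconditionally. Any classical algorithm with $L$-bit answers can re-encode them, using fresh coins and $2\lambda+O(\log L)$ extra bits, so that a superposition query is simulated by at most one classical query, with error $2^{-\lambda}$. In particular, every signature scheme or MAC that is secure against quantum adversaries making classical queries becomes blind-unforgeable and plus-one unforgeable. The keys are unchanged, the reduction is tight, and no assumption is added.

If the coins are chosen only once, the same encoding halves the degree in the polynomial method. This gives secret sharing in which $t+1$ classical shares determine the secret, while $t$ adaptive superposition queries reveal statistically nothing.

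Finally, we show that the coins are needed. The factor-two quantum speedup known for polynomial interpolation has an analogue for every family of functions. As a result, a deterministic $q$-time blind-unforgeable MAC with $\lambda$-bit security and at least $2^\lambda$ messages needs $(2q+1)\lambda-O(q\log q)$ key bits. This is tight, and a randomized MAC needs only the classical $(q+1)\lambda$.
\end{abstract}

\section{Introduction}

Quantum access to a classical oracle can reveal more than classical access does. Zhandry~\cite{Zha15} determined exactly how much more when the oracle is uniform in a group of functions and the goal is to evaluate a homomorphism on it. His motivating examples came from cryptography, and they show a factor of two: a polynomial of degree $d$ withstands $d$ classical queries, but only about $d/2$ quantum ones (see also~\cite{CvDHS16}). For other oracles the loss is much worse, and widely used MACs are broken outright~\cite{KLLN16}.

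One could protect a device by making its hardware measure every input. The study of superposition attacks~\cite{DFNS13,BZ13a,BZ13b} asks whether a \emph{classical algorithm} can be secure without this physical assumption, and at what cost. We consider three instances of the question.

\paragraph{Signatures and MACs.} Boneh and Zhandry~\cite{BZ13a,BZ13b} require that $q$ superposition queries do not yield $q+1$ signed messages. This is \emph{plus-one unforgeability}. They obtain it from any post-quantum signature scheme, with the help of a chameleon hash or a random oracle, and with a polynomial loss in security. Alagic, Majenz, Russell and Song~\cite{AMRS20} showed that the definition overlooks some clear attacks, and proposed \emph{blind unforgeability}. Many-time blind-unforgeable signatures were then built from lattices by Chatterjee, Chung, Liang and Malavolta~\cite{CCLM22}. Can an arbitrary scheme be protected, without further assumptions and without loss?

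\paragraph{Secret Sharing.} Damg{\aa}rd, Funder, Nielsen and Salvail~\cite{DFNS13} proved that a scheme is perfectly secure against corrupting $t$ parties in superposition exactly when it is secure against corrupting $2t$ parties classically. They also showed that the leakage of Shamir's scheme~\cite{Sha79} can be constant when this condition fails. This leaves a gap between the number of shares needed to reconstruct and the number that can safely be exposed. Zhandry~\cite{Zha15} asked whether a tight threshold can be recovered, and suggested using shares that are themselves superpositions.

\paragraph{Key Length.} Classically, a polynomial of degree $q$ is a $q$-time MAC, and its key length is optimal~\cite{WC81,Mau00}. Against superposition queries, degree $3q$ was shown to suffice in~\cite{BZ13a}, and degree $2q$ in~\cite{Zha15}. For constant $q$, no smaller degree works. Is the doubling of the key peculiar to polynomials, or must every MAC pay it?

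\subsection{Our Results}

We answer these questions using one transformation, which we call \emph{masking}. An answer $y$ is replaced by $(s,\,y\oplus\pad(s))$, where $s$ is a short random seed and $\pad$ is a fixed public function. Anyone can remove the mask. To choose $s$, the algorithm applies a fresh pairwise independent function to its input.

\begin{itemize}
\item \textbf{Superposition queries to a masked algorithm are classical} (Theorem~\ref{thm:sim} and Corollary~\ref{cor:compiler}). Any adversary making $q$ superposition queries is simulated by one making at most $q$ classical queries to the original algorithm. The simulation is statistical, efficient and straight-line, and it holds for every key. We work in the standard model of~\cite{BZ13a,BZ13b}: the coins are classical, the same coins serve the whole superposition, and the adversary supplies the response register.

\item \textbf{Masking with fixed seeds halves the degree} (Theorem~\ref{thm:degree}). Suppose each value of a function $f$ is masked once and for all. Then the acceptance probability of a $q$-query algorithm is close to a function of degree $q$ in the values of $f$, instead of $2q$.

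\item \textbf{Every deterministic oracle admits a factor-two speedup} (Theorem~\ref{thm:attack}). Let $F$ be a random function with any distribution, on a large enough domain. With $q$ superposition queries one can predict $F$, at a point that was never queried, with probability about $2^{-H(F)/(2q+1)}$ or more. Here $H(F)$ is the Shannon entropy. The corresponding classical exponent is $H(F)/(q+1)$.
\end{itemize}

These theorems have the following consequences.

\begin{itemize}
\item Every post-quantum signature scheme or MAC becomes blind-unforgeable and plus-one unforgeable when masked, with only a negligible additive loss. A variant turns strong unforgeability into strong plus-one unforgeability.

\item Every secret sharing scheme, for any access structure, becomes statistically secure against superposition attacks on all of its unqualified sets. Masked Shamir sharing has a tight threshold even against adaptive queries, and its shares are classical.

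\item For $q$-time blind-unforgeable MACs with $\lambda$-bit messages and $\lambda$-bit security, the optimal key length is $(q+1)\lambda$ for randomized schemes and $(2q+1)\lambda$ for deterministic ones, up to an additive $O(q\log q)$. So the polynomials of degree $2q$ from~\cite{Zha15} are essentially optimal among \emph{all} deterministic MACs.
\end{itemize}

The results have limits. Masking changes the format of the answers, so it says nothing about games in which that format is fixed, such as those for pseudorandom functions and chosen-ciphertext security. The simulation needs fresh coins for each query. Our attack is efficient in queries, but not necessarily in time. It breaks blind unforgeability, and we leave open the optimal key length of deterministic MACs under the weaker plus-one definition.

\subsection{Our Techniques}

It is tempting to force a measurement by appending a random function of the input to each answer. This fails, because the adversary supplies the response register. It can put the part that receives the random string in the uniform superposition, where adding the string has no effect. More generally, the adversary can select any character of the answer and receive it as a phase.

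We therefore make \emph{every} nontrivial character of the answer nearly unbiased. This is compatible with the answer being decodable, since a small-bias distribution can have very small support. A query now has two parts. Where the character is trivial, the oracle does nothing. Everywhere else, different inputs acquire independent phases of mean nearly zero, so they cannot interfere. The simulator just measures which case holds.

When the seeds are fixed, an adversary can query twice and uncompute the mask, so no classical simulation is possible. We show instead that each input must be paid for twice. We subtract from the query operator the small mean of its nontrivial part. In the expansion of the acceptance probability, every term in which some input occurs exactly once then vanishes. The $2q$ query operators can thus involve only $q$ inputs.

For the attack, there is no group structure and so no counting formula as in~\cite{Zha15}. We follow instead the entropy of the adversary's state. A superposition query increases this entropy twice, once through the function value and once through the input. We bound each increase from below in terms of the success probability of a prediction attack. If all such attacks fail, then $q$ queries extract twice the classical amount of entropy, and the key must have contained it.

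\subsection{Related Work}

Deriving coins from the message by a pairwise independent function is an idea of Boneh and Zhandry~\cite{BZ13a,BZ13b}. Small-bias spaces are due to Naor and Naor~\cite{NN93}, and our explicit pad is the powering construction of~\cite{AGHP92}. Such spaces have been used as substitutes for one-time pads in~\cite{AS04,DS05}. There the seed is a secret key, whereas ours is part of the output.

That an oracle can act like a measurement has been observed in more restricted settings. Garg, Yuen and Zhandry~\cite{GYZ17} use it to define one-time authentication, with a response register that is initially blank. Gunn and Movassagh~\cite{GM24} prove a collapsing property for high-entropy randomized algorithms whose coins come from a random oracle. We know of no earlier unconditional simulation for arbitrary algorithms and arbitrary response registers.

Agarwal, Reimann and Song~\cite{ARS26} recently proved that blind unforgeability implies plus-one unforgeability for deterministic keyed functions, with a loss of order $q^3$. We do not use their theorem, and obtain both notions directly. Meyer and Pommersheim~\cite{MP10} showed that $q$ quantum queries are useless whenever $2q$ classical queries are. Theorem~\ref{thm:degree} removes this factor of two for masked oracles, up to a small error.

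\section{Preliminaries}\label{sec:prelim}

Logarithms are base two. The trace distance is $\frac12\|\rho-\tau\|_1$. Two channels are \emph{$\delta$-close} if their outputs are within trace distance $\delta$ on every input, including inputs entangled with other registers.

\paragraph{Quantum query model.} Let $\Xs$ be a finite set and $G$ a finite abelian group. Unless we say otherwise, $G$ is a set of bit strings under XOR. A superposition query to $T:\Xs\to G$ is the unitary $O_T:\ket{x,y}\mapsto\ket{x,y+T(x)}$. The response register has an orthonormal basis indexed by the characters $\xi$ of $G$, in which
\[O_T\ket{x,\xi}=\xi(T(x))\ket{x,\xi}.\]
The trivial character $\mathbf 1$ corresponds to the uniform superposition. A query \emph{restricted to} $\Xs_0\subseteq\Xs$ acts in this way for $x\in\Xs_0$, and as the identity for other $x$.

A query to a randomized algorithm draws fresh coins, applies $O_T$ for the function $T$ that they determine, and discards the coins. A classical query submits one $x$ and receives $T(x)$, again with fresh coins. Adversaries are quantum even when their queries are classical.

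We use the following standard fact~\cite{BBC01,Zha12}. The probability of any output of a $q$-query algorithm is a sum of terms, each depending on at most $2q$ values of the oracle.

\paragraph{Unforgeability.} The following games apply to both signatures and MACs.
\begin{itemize}
\item \emph{Ordinary.} The adversary makes classical signing queries, and must output a valid pair whose message it did not query. In the \emph{strong} version, any valid pair that the signer did not produce wins.
\item \emph{Plus-one.} The adversary makes $q$ superposition queries, and must output $q+1$ valid pairs with distinct messages. In the \emph{strong} version, only the pairs need be distinct.
\item \emph{Blind.} The adversary chooses a rate $\theta$. Each message is put in a set $B$ independently with probability $\theta$. Superposition queries are answered by $(\text{tag},0)$ outside $B$ and by $(0,1)$ inside $B$; the last bit is the \emph{flag}. The adversary must output a valid pair whose message is in $B$. For efficient adversaries, $\theta$ is a dyadic rational of polynomial length.
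\end{itemize}
The \emph{advantage} is the probability of winning. For a $q$-time MAC, the adversary makes at most $q$ queries and is otherwise unbounded. We assume that honestly generated tags are always accepted.

\paragraph{Entropy.} Write $S$ for von Neumann entropy and $D$ for relative entropy. The entropy of a state is at most the Shannon entropy of its diagonal. If $\Ds$ is the channel of a projective measurement and $\bar\tau=\E_x\tau_x$ is a mixture of states, then
\begin{equation}\label{eq:ent}
S(\Ds\rho)-S(\rho)=D(\rho\,\|\,\Ds\rho),\qquad S(\bar\tau)-\E_x S(\tau_x)=\E_x D(\tau_x\|\bar\tau).
\end{equation}
We also need the standard inequality
\begin{equation}\label{eq:renyi}
D(\rho\|\tau)\ge-2\log\Tr\big(\sqrt\rho\sqrt\tau\big).
\end{equation}
To see it, let $(\alpha_i,u_i)$ and $(\beta_j,v_j)$ be the eigenpairs of $\rho$ and $\tau$. Then $D(\rho\|\tau)=-2\E\log\sqrt{\beta_j/\alpha_i}$, where $(i,j)$ has probability $\alpha_i|\langle u_i|v_j\rangle|^2$. Now apply Jensen's inequality.

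\section{Masked Oracles}\label{sec:mask}

The \emph{bias} of a $G$-valued random variable $W$ is $\max_{\xi\ne\mathbf 1}|\E\xi(W)|$. Call a random function $T:\Xs\to G$ \emph{$\eps$-flat} if every $T(x)$ has bias at most $\eps$, and $T(x),T(x')$ are independent whenever $x\ne x'$.

Given a function $\pad:\bits^\kappa\to\bits^L$, define
\[\Enc(y;s)=(s,\;y\oplus\pad(s)).\]
Both $y$ and $s$ can be read off from $\Enc(y;s)$. We use two pads.

\begin{lemma}\label{lem:explicit}
For even $\kappa$ there is an explicit pad, computable in polynomial time, such that for every $y$ and uniform $s$, the bias of $\Enc(y;s)$ is at most $L\,2^{-\kappa/2}$.
\end{lemma}

\begin{proof}
Write $s=(a,b)$ with $a,b$ in the field of size $2^{\kappa/2}$. Let $\pad(a,b)$ be the first $L$ bits of $(ab,a^2b,\dots,a^Lb)$. As a function of $(a,b)$, a nontrivial character of $\Enc(y;s)$ has the form $\pm(-1)^{\mathrm{tr}(\alpha a+b\,p(a))}$. Here $\mathrm{tr}$ is the field trace, $p$ is a polynomial of degree at most $L$, and $\alpha$ and $p$ are not both zero. If $p=0$, the average over $a$ vanishes. Otherwise the average over $b$ vanishes unless $p(a)=0$, which has probability at most $L\,2^{-\kappa/2}$.
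\end{proof}

The seed length is nearly optimal. In any decodable encoding of $L$ bits by $L+\kappa$ bits, some string has at most $2^\kappa$ encodings. If its encoding has bias $\eps$, Parseval's identity gives $1+2^{L+\kappa}\eps^2\ge2^L$, so $\kappa\ge2\log(1/\eps)-1$.

The second pad allows the masked value to depend on the seed. It also works for any group law on the response register.

\begin{lemma}\label{lem:random}
Fix a function $f:\bits^n\times\bits^\kappa\to\bits^L$ and an abelian group law on $\bits^{\kappa+L}$. Let $2w\ge n+\kappa+L$, and draw $\pad$ from a $2w$-wise independent family. Let $\beta$ be the largest bias of $\Enc(f(x,s);s)$, for uniform $s$, over all $x$. Then $\E\beta\le4w\,2^{-\kappa/2}$.
\end{lemma}

\begin{proof}
Put $N=2^\kappa$, and fix $x$ and $\xi\ne\mathbf 1$. Let $Z_s=\xi(\Enc(f(x,s);s))$. Its mean over the pad is $\E_y\xi(s,y)$, and these means sum to zero over $s$. Hence $\sum_sZ_s=\sum_s(Z_s-\E Z_s)$. The centered variables have modulus at most $2$ and are $2w$-wise independent.

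Expand $\E|\sum_s(Z_s-\E Z_s)|^{2w}$ as a sum over $2w$-tuples of seeds. A tuple in which some seed occurs once contributes zero. Every other tuple has at most $w$ distinct entries, so there are at most $N^ww^{2w}$ of them. Therefore
\[\E\Big|\frac1N\sum_sZ_s\Big|^{2w}\le\frac{(2w)^{2w}}{N^w}.\]
There are at most $2^{2w}$ pairs $(x,\xi)$. Summing over them gives $\E\beta^{2w}\le(4w)^{2w}/N^w$, and the claim follows from Jensen's inequality.
\end{proof}

\paragraph{Masking.} Let $A_K(x;r)$ be any classical algorithm with key $K$, coins $r$, $n$-bit inputs and $L$-bit outputs. It may be deterministic. The \emph{masked} algorithm has as additional coins a pairwise independent function $h:\bits^n\to\bits^\kappa$ with uniform values, and outputs
\[\Enc\big(A_K(x;r);\,h(x)\big).\]
It uses the pad of Lemma~\ref{lem:explicit}, and its \emph{error parameter} is $\eps=L\,2^{-\kappa/2}$.

\paragraph{Variant: Masking with a Bound Seed.} A masked signature can be re-masked with another seed, which defeats strong unforgeability. To prevent this, let $A_K$ take inputs of $n+\kappa$ bits, and output
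\[\Enc\big(A_K(x\|h(x);r);\,h(x)\big).\]
Here the pad is drawn once as in Lemma~\ref{lem:random}, independently of $K$, and made public. The error parameter is $\eps=4w\,2^{-\kappa/2}$.

\section{Our Main Theorems}\label{sec:main}

\begin{theorem}\label{thm:sim}
Let $\Xs_0\subseteq\Xs$. There is a procedure $\Sim$ that makes at most one classical query, always at a point of $\Xs_0$, and has the following property. For every $\eps$-flat random function $T$, the channel $\Sim^T$ is $2\eps$-close to one superposition query to $T$ restricted to $\Xs_0$.
\end{theorem}

For bit strings under XOR, $\Sim$ is efficient, given two queries to the indicator function of $\Xs_0$.

\begin{corollary}\label{cor:compiler}
Let $\Qs$ make $q$ superposition queries to the masked version of $A_K$, restricted to $\Xs_0$. There is an algorithm $\Qs'$ making at most $q$ classical queries to $A_K$, all in $\Xs_0$, such that for every $K$ the final states of $\Qs$ and $\Qs'$ are within trace distance $2q\eps$. The algorithm $\Qs'$ runs $\Qs$ once, replacing each query by $\Sim$.

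With a bound seed, the same holds on average over the pad, and the classical queries have the form $x\|s$ with $x\in\Xs_0$.
\end{corollary}

\begin{proof}
Fix $K$ and $r$. As a random function determined by $h$, the masked algorithm is $\eps$-flat by Lemma~\ref{lem:explicit}, so Theorem~\ref{thm:sim} applies. Now average over $r$. The classical query made by $\Sim$ at $x$ is then answered by $\Enc(A_K(x;r);s)$ for fresh $r$ and $s$, which costs one classical query to $A_K$. Replace the $q$ queries one at a time and use the triangle inequality.

With a bound seed, the function is $\beta$-flat for some $\beta=\beta(K,r,\pad)$. For fixed $K$ and $\pad$, the total error is at most $2q\E_r\beta$. By Lemma~\ref{lem:random}, its mean over the pad is at most $2q\eps$.
\end{proof}

Since the comparison is between channels, the corollary remains true if $\Qs$ has quantum side information about $K$, or access to other oracles, including a random oracle.

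\medskip
The second theorem concerns seeds that are chosen once. Given $f:\Xs\to\bits^L$, let $T_f(x)=\Enc(f(x);s_x)$, where the $s_x$ are independent and uniform. We use the explicit pad, with $\eps=L\,2^{-\kappa/2}$.

\begin{theorem}\label{thm:degree}
Let $\Qs$ make $q$ superposition queries, all to the same function $T_f$. There is a function $p(f)=\sum_{J\subseteq\Xs,\,|J|\le q}p_J(f|_J)$ such that for every $f$,
\[\big|\Pr[\Qs^{T_f}\text{ accepts}]-p(f)\big|\le(1+\eps)^{2q}-1,\]
where the probability includes the choice of seeds. In particular, if two distributions on $f$ agree on every set of $q$ inputs, then $\Qs$ distinguishes them with advantage at most $8q\eps$.
\end{theorem}

Degree $q$ cannot be lowered, since $q$ classical queries read $q$ values of $f$. Nor can the conclusion be strengthened to classical simulation. Two queries to $T_f$ implement one superposition query to $f$: compute $T_f(x)$, unmask it into the response register, and uncompute.

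\medskip
The third theorem is an attack on an arbitrary random function $F:\Xs\to G$. For nonempty $Z\subseteq\Xs$, one query prepares the state
\[\ket{\psi_Z^F}=\frac1{\sqrt{|Z|}}\sum_{x\in Z}\ket{x,F(x)}.\]
A \emph{simple predictor} fixes at most $q$ disjoint sets $Z_i$ and a point $x^*$ outside all of them. It prepares the states $\ket{\psi^F_{Z_i}}$, measures them jointly, and outputs a guess for $F(x^*)$. Its queries have no amplitude on $x^*$. A classical query is the case $|Z_i|=1$.

\begin{theorem}\label{thm:attack}
Let $q\ge1$ and $m=\lfloor(|\Xs|-1)/q\rfloor\ge1$. Let $\gamma$ be the largest success probability of a simple predictor with at most $q$ queries. Then
\[H(F)\ \ge\ (q+1)\log\frac1\gamma+q\log\frac1{\gamma+1/m}.\]
In particular, $\gamma+1/m\ge2^{-H(F)/(2q+1)}$.
\end{theorem}

We prove the three theorems in order.

\subsection{The Simulator}\label{sec:simproof}

For $x\in\Xs_0$ define the projectors
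\[P_x=\ket x\bra x\otimes\big(I-\ket{\mathbf 1}\bra{\mathbf 1}\big),\qquad P=I-\sum_{x\in\Xs_0}P_x.\]
All operators are extended by the identity to the adversary's other registers.

The simulator performs the projective measurement consisting of $P$ and the $P_x$. On outcome $P$, it does nothing. On outcome $P_x$, it queries $x$ classically and adds the answer to the response register. To carry out the measurement, it first tests coherently whether both $x\in\Xs_0$ and $\xi\ne\mathbf 1$, and measures $x$ only if so.

The restricted query operator is $O_T=P+\sum_xO_TP_x$, and $O_TP_x$ depends on $T$ only through $T(x)$. Thus
\[\Sim^T(\rho)=P\rho P+\sum_x\E\big[O_TP_x\,\rho\,P_xO_T^\dagger\big].\]
Put $M_x=\E[O_TP_x]$ and $M=\sum_xM_x$. These operators are diagonal in the basis $\ket{x,\xi}$. Their nonzero entries are numbers $\E\xi(T(x))$ with $\xi\ne\mathbf 1$. Hence $\|M\|\le\eps$ and $M_x^\dagger M_x\preceq\eps^2P_x$.

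Now expand the true channel $\E[O_T\rho O_T^\dagger]$. For $x\ne x'$, pairwise independence gives
\[\E\big[O_TP_x\,\rho\,P_{x'}O_T^\dagger\big]=M_x\rho M_{x'}^\dagger.\]
The terms with $x=x'$ and the term $P\rho P$ are exactly those of the simulator. Therefore
\[\E[O_T\rho O_T^\dagger]-\Sim^T(\rho)=M\rho P+P\rho M^\dagger+M\rho M^\dagger-\sum_xM_x\rho M_x^\dagger.\]
The first two terms each have trace norm at most $\eps$. The operators $M\rho M^\dagger$ and $\sum_xM_x\rho M_x^\dagger$ are positive, and each has trace at most $\eps^2$. We may assume $\eps\le1$, so the trace distance is at most $\eps+\eps^2\le2\eps$. This proves Theorem~\ref{thm:sim}.

\subsection{Fixed Seeds}

Keep the notation above, with $\Xs_0=\Xs$ and $T=T_f$. Expectations are over the seeds. Define
\[\Delta_x=O_TP_x-M_x,\qquad\widetilde O=O_T-M=P+\sum_x\Delta_x.\]
The operator $\Delta_x$ depends only on $f(x)$ and $s_x$, and has mean zero. The projector $P$ depends on neither $f$ nor the seeds.

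Purify $\Qs$, so that its final state is $\ket\phi=U_qO_T\cdots U_1O_TU_0\ket0$ and it accepts with probability $\bra\phi\Lambda\ket\phi$, for a projector $\Lambda$. Let $\ket{\widetilde\phi}$ be the vector obtained by replacing each $O_T$ with $\widetilde O$. Since $\|\widetilde O-O_T\|\le\eps$, we have $\|\widetilde\phi-\phi\|\le\eta:=(1+\eps)^q-1$. So for every choice of seeds,
\[\big|\bra{\widetilde\phi}\Lambda\ket{\widetilde\phi}-\bra\phi\Lambda\ket\phi\big|\le2\eta+\eta^2=(1+\eps)^{2q}-1.\]

Set $p(f)=\E\bra{\widetilde\phi}\Lambda\ket{\widetilde\phi}$. This expression contains $2q$ copies of $\widetilde O$ or its adjoint. Expand each copy as $P+\sum_x\Delta_x$. Consider a term in which some $x$ occurs exactly once. It is linear in $\Delta_x$ or $\Delta_x^\dagger$, and its other factors are independent of $s_x$, so its expectation is zero. In each remaining term, every input that occurs does so at least twice. Such a term involves a set $J$ of at most $q$ inputs, and its expectation depends only on $f|_J$. Hence $p$ has the required form.

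If two distributions agree on every $q$ inputs, then $p$ has the same mean under both. The advantage is then at most $2((1+\eps)^{2q}-1)$. This is at most $8q\eps$ when $2q\eps\le1$, and otherwise the claimed bound is trivial. This proves Theorem~\ref{thm:degree}.

\subsection{The Attack}

Let $\pi_f=\Pr[F=f]$, and suppose the adversary holds a unit vector $\ket{\phi_f}$ when $F=f$. Define the linear map $V:\ket f\mapsto\sqrt{\pi_f}\ket{\phi_f}$ and the Gram matrix $\sigma=V^\dagger V$. This is a density matrix with diagonal $\pi$.

For a function $u$ of $f$, let $\Ds_u$ be the channel that measures $u$. It keeps the entry $(f,f')$ of a matrix when $u(f)=u(f')$, and sets it to zero otherwise. Let $g(v|u)$ be the best probability of guessing $v(F)$ from $u(F)$ and $\ket{\phi_F}$. The following lemma relates overlaps of measured Gram matrices to guessing.

\begin{lemma}\label{lem:overlap}
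For any functions $u,v$ of $f$,
\[\Tr\big(\sqrt{\Ds_u\sigma}\sqrt{\Ds_v\sigma}\big)\le\sqrt{g(v|u)\,g(u|v)}.\]
\end{lemma}

\begin{proof}
Let $Q_a$ and $Q'_b$ be the commuting projectors onto $u(f)=a$ and $v(f)=b$. Put
\[\rho_a=VQ_aV^\dagger,\qquad\rho'_b=VQ'_bV^\dagger,\qquad\rho_{ab}=VQ_aQ'_bV^\dagger.\]
These are the adversary's subnormalized states on the corresponding events. Inverses below are taken on supports. By the singular value decomposition of $VQ_a$, the square root of $Q_a\sigma Q_a$ is $Q_aV^\dagger\rho_a^{-1/2}VQ_a$, and similarly for $Q'_b$. The trace in the lemma therefore equals
\[\sum_{a,b}\Tr\big(\rho_a^{-1/2}\rho_{ab}\,{\rho'_b}^{-1/2}\rho_{ab}\big)=\sum_{a,b}\Tr(X_{ab}Y_{ab}),\]
where $X_{ab}=\rho_{ab}^{1/2}\rho_a^{-1/2}\rho_{ab}^{1/2}$ and $Y_{ab}=\rho_{ab}^{1/2}{\rho'_b}^{-1/2}\rho_{ab}^{1/2}$. By Cauchy--Schwarz, it is at most the square root of $(\sum\Tr X_{ab}^2)(\sum\Tr Y_{ab}^2)$.

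For each $a$, the operators $\rho_a^{-1/2}\rho_{ab}\rho_a^{-1/2}$ form a measurement on the support of $\rho_a$. It is the pretty good measurement~\cite{HW94} for $b$. Its overall success probability is
\[\sum_{a,b}\Tr\big(\rho_a^{-1/2}\rho_{ab}\rho_a^{-1/2}\rho_{ab}\big)=\sum_{a,b}\Tr X_{ab}^2,\]
so this sum is at most $g(v|u)$. In the same way, $\sum\Tr Y_{ab}^2\le g(u|v)$.
\end{proof}

Now choose disjoint sets $Z_1,\dots,Z_q$ of size $m$, and a point $x^*$ outside them. Let $\sigma_j$ be the Gram matrix for $\ket{\phi_f}=\bigotimes_{i\le j}\ket{\psi^f_{Z_i}}$. The state $\sigma_0$ is pure. Write $\Ds_x$ for the measurement of $f(x)$. The inner product $\langle\psi^f_Z|\psi^{f'}_Z\rangle$ is the fraction of $Z$ on which $f$ and $f'$ agree, so
\begin{equation}\label{eq:rec}
\sigma_j=\E_{x\in Z_j}\Ds_x\sigma_{j-1}.
\end{equation}

\paragraph{Entropy from the value.} Let $0\le j\le q$ and $x\notin Z_1\cup\dots\cup Z_j$. Guessing $F(x)$ from the first $j$ states is a simple predictor. Lemma~\ref{lem:overlap}, with $u(f)=f(x)$ and $v$ constant, gives $\Tr(\sqrt{\Ds_x\sigma_j}\sqrt{\sigma_j})\le\sqrt\gamma$. By \eqref{eq:ent} and \eqref{eq:renyi},
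\begin{equation}\label{eq:value}
S(\Ds_x\sigma_j)-S(\sigma_j)\ge\log\frac1\gamma.
\end{equation}

\paragraph{Entropy from the input.} Let $1\le j\le q$. For $x\in Z_j$ put $\tau_x=\Ds_x\sigma_{j-1}$, and let $R=\E_x\sqrt{\tau_x}$. We use \eqref{eq:rec}, \eqref{eq:ent} and \eqref{eq:renyi}, followed by Jensen's inequality and Cauchy--Schwarz:
\[S(\sigma_j)-\E_xS(\tau_x)\ \ge\ -2\E_x\log\Tr\big(\sqrt{\tau_x}\sqrt{\sigma_j}\big)\ \ge\ -2\log\Tr\big(R\sqrt{\sigma_j}\big)\ \ge\ -\log\Tr R^2.\]
(This is the familiar cutoff-rate bound on the Holevo quantity; see~\cite{Hol00}.)

We have $\Tr R^2=\E_{x,x'}\Tr(\sqrt{\tau_x}\sqrt{\tau_{x'}})$. The terms with $x=x'$ contribute $1/m$. For $x\ne x'$, guessing $F(x')$ from $F(x)$ and the first $j-1$ states is a simple predictor with $j\le q$ queries. The same is true with $x$ and $x'$ exchanged. By Lemma~\ref{lem:overlap}, each such term is at most $\gamma$. Hence
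\begin{equation}\label{eq:input}
S(\sigma_j)-\E_{x\in Z_j}S(\Ds_x\sigma_{j-1})\ge\log\frac1{\gamma+1/m}.
\end{equation}

\paragraph{Summing up.} By \eqref{eq:value} and \eqref{eq:input}, each difference $S(\sigma_j)-S(\sigma_{j-1})$ is at least $\log\frac1\gamma+\log\frac1{\gamma+1/m}$. Add these for $j=1,\dots,q$, and apply \eqref{eq:value} once more, at $x^*$. This gives
\[S(\Ds_{x^*}\sigma_q)\ge(q+1)\log\frac1\gamma+q\log\frac1{\gamma+1/m}.\]
The state on the left has diagonal $\pi$, so its entropy is at most $H(F)$. This proves Theorem~\ref{thm:attack}.

\section{Applications}\label{sec:apps}

\subsection{Signatures and MACs}

To mask a signature scheme or MAC, we mask its signing algorithm. The verifier removes the mask and runs the original verification. With a bound seed $s$, it verifies on the message $x\|s$.

\begin{theorem}\label{thm:sig}
Let $\Sigma$ be any signature scheme or MAC. Suppose an adversary making $q$ superposition queries wins the blind game or the plus-one game against masked $\Sigma$ with probability $\delta$. Then an adversary making at most $q$ classical queries wins the ordinary game against $\Sigma$ with probability at least $\delta-2q\eps$. It runs the first adversary once, with polynomial additive overhead.

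The same holds with a bound seed. In that case the strong plus-one game also reduces to the strong ordinary game, with the same parameters.
\end{theorem}

We note two consequences.
\begin{itemize}
\item Post-quantum one-way functions give signatures secure against classical queries~\cite{Son14}. So they also give signatures that are both blind-unforgeable and plus-one unforgeable, in the plain model.
\item A deployed post-quantum scheme can keep its keys and its concrete security analysis. Masking adds $2\lambda+O(\log L)$ bits to a signature, and $q\,2^{-\lambda}$ to the forgery probability.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:sig}]
For the plus-one game, run the algorithm $\Qs'$ of Corollary~\ref{cor:compiler}. With probability at least $\delta-2q\eps$ it outputs valid pairs on $q+1$ distinct messages. It has queried at most $q$ messages and can record them. Output the unmasked pair for a message that was not queried.

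For the blind game, fix $B$. A blinded query is a signing query restricted to the complement of $B$, followed by adding the indicator of $B$ to the flag. So $\Qs'$ queries only messages outside $B$, and a valid pair with its message in $B$ is an ordinary forgery. The reduction samples $B$ itself. It makes $3q$ superposition queries to the indicator of $B$, and the winning event depends on one more value. By the fact recalled in Section~\ref{sec:prelim}, a $(6q+1)$-wise independent indicator gives the same winning probability, and this can be sampled efficiently.

With a bound seed, unmasking sends $(x,(s,c))$ to $(x\|s,\;c\oplus\pad(s))$. This map preserves validity, and $x\|s$ is a new message whenever $x$ is. So both arguments still apply. The map is also injective. Hence $q+1$ distinct valid pairs become $q+1$ distinct valid pairs for $\Sigma$, and the signer produced at most $q$ of them.
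\end{proof}

Corollary~\ref{cor:compiler} applies in the same way to other games. For selectively secure identity-based or attribute-based encryption, we mask the key extraction algorithm and let $\Xs_0$ be the set of permitted key queries. For a three-move proof that is zero-knowledge against quantum verifiers, we mask the prover's response. A verifier that sends its challenge in superposition is then simulated by one that sends a classical challenge. This gives zero knowledge against the superposition attacks of~\cite{DFNS13}, with the soundness and setup of the original proof.

\subsection{Secret Sharing}

Take a secret sharing scheme with $k$ parties and $L$-bit shares. The dealer masks each share with its own independent seed, using the explicit pad. Each party can unmask its share, so the same sets can reconstruct. Call a set \emph{unqualified} if the distribution of its original shares does not depend on the secret.

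There are two attack models. In that of~\cite{Zha15}, the adversary makes adaptive superposition queries to the function taking a party to its share. In that of~\cite{DFNS13}, it makes one query on a superposition of sets $J$, and the share of each $i\in J$ is added to the $i$th block of the response register.

\begin{theorem}\label{thm:sharing}
For any two secrets, the masked scheme satisfies the following.
\begin{enumerate}
\item If all sets of size $t$ are unqualified, then $t$ adaptive superposition queries distinguish the secrets with advantage at most $8t\eps$.
\item One query on a superposition of unqualified sets distinguishes the secrets with advantage at most $8k\eps$.
\end{enumerate}
\end{theorem}

For Shamir's scheme of degree $t$, any $t+1$ classical shares thus reconstruct the secret, while $t$ superposition queries have negligible advantage. This is the tight threshold sought in~\cite{Zha15}. The characterization in~\cite{DFNS13} shows that at this threshold the error cannot be zero.

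\begin{proof}[Proof of Theorem~\ref{thm:sharing}]
Part 1 is Theorem~\ref{thm:degree}, with $f(i)$ the original share of party $i$.

For part 2, let $T(i)$ be the masked share. The query $O$ multiplies the basis vector $\ket{J,\xi_1,\dots,\xi_k}$ by $\prod_{i\in J^*}\xi_i(T(i))$, where $J^*=\{i\in J:\xi_i\ne\mathbf 1\}$. Fix the original shares, and define $\widetilde O$ by subtracting from each factor its mean over the seed. Each mean has modulus at most $\eps$, so $\|\widetilde O-O\|\le(1+\eps)^k-1$. As before, replacing $O$ by $\widetilde O$ changes the acceptance probability by at most $(1+\eps)^{2k}-1$.

Let $\rho$ be the adversary's query state, and consider an entry of $\E[\widetilde O\rho\widetilde O^\dagger]$. If its row and column have different sets $J^*$, then some party contributes exactly one centered factor, and the entry is zero. If they have the same set $J^*$, the entry depends only on the original shares in $J^*$. This set is unqualified, so the average of the entry over the dealer's coins does not depend on the secret. The advantage is therefore at most $2((1+\eps)^{2k}-1)$, and hence at most $8k\eps$.
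\end{proof}

\subsection{Key Length}

\begin{theorem}\label{thm:key}
Consider unbounded adversaries making at most $q\ge1$ superposition queries.
\begin{enumerate}
\item For every $\eta>0$ there is a randomized MAC on $\lambda$-bit messages, with a key of $(q+1)\lambda$ bits, whose blind and plus-one advantages are at most $2^{-\lambda}+\eta$.
\item There is a deterministic MAC on $\lambda$-bit messages, with a key of $(2q+1)\lambda$ bits, whose blind advantage is at most $2^{-\lambda}$.
\item If a deterministic MAC has blind advantage at most $\delta$ and at least $1/\delta$ messages, then its key $K$ satisfies
\[H(K)\ge(2q+1)\log\frac1{(8q+3)\delta}.\]
\end{enumerate}
\end{theorem}

Part 1 matches the lower bound of $(q+1)\log(1/\delta)$ for classical forgery probability $\delta$~\cite{Mau00}. That bound carries over to the blind game with a loss of $O(q\log q)$: at rate $1/(q+1)$, a classical forger has its target blinded and its queries unblinded with probability at least $1/(e(q+1))$. Parts 2 and 3 also match up to $O(q\log q)$. Part 2 is a direct use of the polynomial method, included to show that part 3 is tight.

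\begin{proof}[Proof of Theorem~\ref{thm:key}]
\emph{Part 1.} A random polynomial of degree at most $q$ over $\F_{2^\lambda}$ has forgery probability $2^{-\lambda}$ after $q$ classical queries. Mask it with $2q\eps\le\eta$ and apply Theorem~\ref{thm:sig}. Masking adds nothing to the key.

\emph{Part 2.} Let $F$ be a random polynomial of degree at most $2q$, and fix $B$. For $x\in B$, the probability $p_{x,y}(F)$ of outputting $(x,y)$ is a sum of terms, each depending on at most $2q$ values of $F$ outside $B$. Each term is independent of $F(x)$. The winning probability is therefore $2^{-\lambda}\sum_{x\in B,y}\E p_{x,y}(F)\le2^{-\lambda}$.

\emph{Part 3.} Let $F$ be the tagging function, so that $H(F)\le H(K)$. Take a simple predictor with sets $Z_1,\dots,Z_j$, target $x^*$ and success probability $\gamma$. Run it in the blind game at rate $\theta=1/(2q+1)$, measuring the flag after each query and giving up if it is $1$. The subnormalized state obtained from the $i$th query is
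\[\frac1{\sqrt{|Z_i|}}\sum_{x\in Z_i\setminus B}\ket{x,F(x)}.\]
For fixed $F$, its mean over $B$ is $(1-\theta)\ket{\psi^F_{Z_i}}$. These vectors are independent of one another and of the event $x^*\in B$. The probability of guessing $F(x^*)$ is a positive semidefinite quadratic form in their tensor product, and so is convex in it. By Jensen's inequality,
\[\delta\ge\theta(1-\theta)^{2j}\gamma\ge\frac{\gamma}{e(2q+1)}.\]

We may assume $(8q+3)\delta<1$, since otherwise the bound is trivial. Then $|\Xs|\ge1/\delta>2q$, so $m\ge(|\Xs|-q)/q\ge1/(2q\delta)$. It follows that
\[\gamma+\frac1m\le\big(e(2q+1)+2q\big)\delta\le(8q+3)\delta.\]
Theorem~\ref{thm:attack} now gives the result.
\end{proof}

\end{document}
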